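\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,xcolor}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dn}[1]{\lVert #1\rVert_\diamond}

\begin{document}

\title{Sparse Sherman's Algorithm for Multiway Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the C\u{a}linescu--Karloff--Rabani relaxation of Multiway Cut to within a factor $1+\epsilon$ in $\tilde O(\epsilon^{-3}m)$ time on graphs with $n$ vertices and $m$ edges, however large the number $k$ of terminals is. For every constant $\epsilon>0$, this yields a $(1.2787+\epsilon)$-approximation for Multiway Cut in near-linear time and polylogarithmic depth, which matches up to $\epsilon$ the best published polynomial-time ratio. Near-linear time was previously known only for ratio $2+\epsilon$, and every ratio bounded below $2$ required solving a linear program with $\Omega(kn)$ variables.

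We build on the idea of Li and Saranurak~\cite{LS25} of rounding small weights to zero inside Sherman's flow algorithm. We run one instance of Multiplicative Weights Update (MWU) on each cluster of a congestion approximator, so that few commodities have large potential at any vertex, and we let only those commodities send flow. The rounded potentials then give a sparse, nearly optimal solution.
\end{abstract}

\section{Introduction}

Multiway Cut is the classical extension of minimum $s$-$t$ cut to more than two terminals. Given an undirected graph $G=(V,E)$ with capacities $c$ and terminals $t_1,\ldots,t_k$, the goal is to split $V$ into $k$ parts, one for each terminal, while minimizing the capacity of the edges between parts. Dahlhaus et al.~\cite{DJP94} proved that the problem is APX-hard for $k\ge3$, and obtained a $(2-2/k)$-approximation by isolating each terminal with a minimum cut. C\u{a}linescu, Karloff, and Rabani~\cite{CKR00} reached $3/2$ with the following linear program, now called the \emph{CKR relaxation}, which places the vertices in the probability simplex $\Delta_k\subseteq\R^k$:
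\begin{equation}\label{eq:ckr}
\LP=\min\Big\{\sum_{(u,v)\in E}c_{uv}\cdot\tfrac12\|x_u-x_v\|_1\ :\ x_v\in\Delta_k\ \ \forall v\in V,\quad x_{t_j}=e_j\ \ \forall j\in[k]\Big\}.
\end{equation}
Better rounding schemes for the same program followed~\cite{KKS04,BNS18,SV14}, most recently the ratio $1.2787$ of Brakensiek, Huang, Potechin, and Zwick~\cite{BHPZ26}. Little room is left. The integrality gap of (\ref{eq:ckr}) is at least $1.2325$ for large $k$~\cite{CM26}, and beating the gap is Unique-Games-hard~\cite{MNRS08}.

Running times have not kept pace with these ratios. All $k$ isolating cuts can be found with $O(\log k)$ maximum flows~\cite{LP20,AKT21}, so ratio $2$ takes $m^{1+o(1)}$ time~\cite{CKL22}. Approximate isolating cuts give ratio $2+\epsilon$ in near-linear time~\cite{LNPS23}. Every known ratio bounded below $2$, however, starts by solving (\ref{eq:ckr}), whose solution alone has $kn$ coordinates. A standard first-order method spends $\Theta(km)$ time on each iteration, as in $k$-commodity flow~\cite{She17}. On sparse graphs with many terminals, both quantities are quadratic. Chekuri and Madan~\cite{CM16} noted the lack of fast solvers for the submodular generalization of (\ref{eq:ckr}). To our knowledge, it has remained open whether ratio $2-\Omega(1)$ is possible in near-linear time, or even in $o(kn)$ time on sparse graphs.

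A separate development concerns \emph{local} flow algorithms. Li and Saranurak~\cite{LS25} viewed Sherman's algorithm~\cite{She13} as an instance of MWU and observed that its oracle may treat small weights as zero. Each commodity then touches only a small part of the graph. This let them avoid the $km$ bound for multi-commodity flow with moderate $k$ and total demand on unit-capacity expanders.

In this work, we use their idea to remove the factor $k$ from the time needed to solve (\ref{eq:ckr}), on general capacitated graphs.

\begin{theorem}[CKR relaxation]\label{thm:lp}
Given a capacitated undirected graph with $m$ edges, any number of terminals, and $\epsilon\in(0,1)$, a randomized algorithm finds with high probability a feasible solution $x$ of \textup{(\ref{eq:ckr})} of value at most $(1+\epsilon)\LP$ in which every $x_v$ has $O(1/\epsilon)$ nonzero coordinates. It takes $\tilde O(\epsilon^{-3}m)$ time and $\tilde O(\epsilon^{-2})$ depth.
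\end{theorem}

We then show that \emph{any} rounding scheme can be applied to such a solution by running it in dimension $O(\epsilon^{-2})$ instead of $k$. This answers the question above.

\begin{theorem}[Multiway Cut]\label{thm:cut}
For every constant $\epsilon>0$, a randomized algorithm finds with high probability a $(1.2787+\epsilon)$-approximate multiway cut, for any number of terminals, in expected $\tilde O(m)$ time and $\polylog(n)$ depth.
\end{theorem}

The constant $1.2787$ is that of~\cite{BHPZ26}, whose scheme we use as a black box. Any better scheme, however slow, would improve Theorem~\ref{thm:cut} accordingly (see Theorem~\ref{thm:transfer}).

\subsection{Our Techniques}

We regard each terminal as a commodity and $x_{v,j}$ as the \emph{potential} of commodity $j$ at vertex $v$. As in the presentation of Sherman's algorithm in~\cite{LS25}, each round saturates the edges in the downhill direction and then raises the potential wherever flow accumulates. To converge in polylogarithmically many rounds on a general graph, we move the potentials of entire \emph{clusters}, taken from a congestion approximator. The difficulty is that a round still costs $\Theta(km)$ time.

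The remedy of~\cite{LS25} is to round small potentials to zero before choosing the flow. Two things must then be shown: that few potentials survive, and that the rounding is harmless. Li and Saranurak prove the first by bounding the total excess, in an argument that needs unit capacities and single-vertex clusters. They prove the second by discarding only weights that MWU can absorb as additive error. We need a different reason for each.

For the first, we give every cluster its own MWU instance, whose experts are the commodities, and we normalize the instances separately. A cluster then contributes a vector of $\ell_1$-norm at most $4$ to each of its vertices. Hence only $\tilde O(1/\epsilon)$ potentials at a vertex exceed $\Theta(\epsilon)$, whatever the capacities are. We show that an optimal solution can be cheaply expressed with cluster vectors this short.

For the second, the discarded potentials may make up most of the mass at a vertex, so they cannot be treated as a small error. Instead, we take the rounded potentials as the output. MWU has low regret against every sequence of flows, including the sparse flows that respond to the rounded potentials. For these flows, low regret says that the rounded potentials are cheap on average. They can be made feasible by rescaling them and giving all missing mass to a single terminal.

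\subsection{Preliminaries}

The graph $G$ is connected, and its capacities are positive integers bounded by $\poly(n)$. We assume $2\le k<n$, since the problem is otherwise trivial. Arithmetic operations have unit cost, $\tilde O(\cdot)$ hides $\polylog(n)$ factors, and the time of a parallel algorithm means its total work. High probability means $1-1/\poly(n)$. We write $\OPT\ge\LP$ for the minimum capacity of a multiway cut, and $\delta(S)$ for the capacity of the edges leaving $S\subseteq V$.

For a vector $d$, let $\|d\|_0$ be its number of nonzero entries, let $d^+,d^-\ge0$ be its positive and negative parts, and let $d(J)=\sum_{j\in J}d_j$. Sparse vectors are stored as sorted lists. On $\R^k$ we use the norm
\begin{equation}\label{eq:norm}
\dn d=\max_{J\subseteq[k]}|d(J)|=\max\{\|d^+\|_1,\|d^-\|_1\}=\tfrac12\big(\|d\|_1+|d([k])|\big).
\end{equation}
For $x\in\R^{V\times[k]}$ with rows $x_v$, define
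\[ \cost(x)=\sum_{(u,v)\in E}c_{uv}\dn{x_u-x_v}. \]
We call $x$ a \emph{potential} if $x_{t_j}=e_j$ for all $j$, and \emph{feasible} if moreover every row lies in $\Delta_k$. By (\ref{eq:norm}), the cost of a feasible $x$ is its value in (\ref{eq:ckr}). Fix a feasible $x^*$ with $\cost(x^*)=\LP$.

Orient the edges arbitrarily, and let $B$ be the incidence matrix, so that $(Bf)_v$ is the net amount that a flow $f\in\R^E$ sends out of $v$. A \emph{demand} is a vector $b\in\R^V$ with $b(V)=0$. The flow $f$ \emph{routes $b$ with congestion $\beta$} if $Bf=b$ and $|f(u,v)|\le\beta c_{uv}$ on every edge. A $k$-commodity flow $f\in\R^{E\times[k]}$ has columns $f_j$ and rows $f(u,v)$, and satisfies
\[ \langle x,Bf\rangle=\sum_{(u,v)\in E}\langle x_u-x_v,f(u,v)\rangle. \]

A family of sets is \emph{laminar} if any two members are disjoint or nested. Its \emph{height} is the largest number of members containing one vertex. Our solver uses the following known result, and this is the only place where the bound on the capacities is needed.

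\begin{theorem}[\cite{RST14,Pen16}; in parallel, \cite{AKL24}]\label{thm:known}
Consider a connected graph with at most $n$ vertices, at most $m$ edges, and positive integer capacities bounded by $\poly(n)$. Each of the following can be computed with high probability in $\tilde O(m)$ time and $\polylog(n)$ depth:
\begin{enumerate}
\item a $2$-approximate minimum cut between two given vertices;
\item a \emph{congestion approximator}, that is, a laminar family of height $\polylog(n)$ such that every demand $b$ with $|b(C)|\le\delta(C)$ for all members $C$ can be routed with congestion $\beta$, for a known $1\le\beta\le\polylog(n)$.
\end{enumerate}
\end{theorem}

\section{Sparse Sherman's Algorithm}

This section proves Theorem~\ref{thm:lp}. We first show that sparse solutions exist, then describe the space in which we search for one, and finally give the algorithm.

\subsection{Sparse Solutions}

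Fix a threshold $\theta\in(0,1)$. The \emph{rounding} of a potential $x$ is the matrix $\tilde x$ given by
\[ \tilde x_{v,j}=\max\{x_{v,j}-\theta,\ 0\}. \]
Subtracting $\theta$ from the large entries keeps this map continuous, so that it does not stretch short edges.

\begin{lemma}[Repair]\label{lem:repair}
Let $x$ be a potential with rounding $\tilde x$. Then $\cost(\tilde x)\le\cost(x)$. Moreover, given only $\tilde x$, we can compute in $O(n+\|\tilde x\|_0)$ time and $O(\log n)$ depth a feasible $\hat x$ with
\[ \cost(\hat x)\le\frac{\cost(\tilde x)}{1-\theta}\qquad\text{and}\qquad\|\hat x_v\|_0\le1+\frac{\|x_v\|_1}\theta\quad\text{for all }v\in V. \]
\end{lemma}
\begin{proof}
The map $t\mapsto\max\{t-\theta,0\}$ is nondecreasing and $1$-Lipschitz. It therefore shrinks both the positive and the negative part of $x_u-x_v$, which gives the first claim. Now define
\[ p_v=\frac{\tilde x_v}{\max\{1-\theta,\|\tilde x_v\|_1\}},\qquad\hat x_v=p_v+(1-\|p_v\|_1)e_1. \]
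Then $\hat x_v\in\Delta_k$, and $\tilde x_{t_j}=(1-\theta)e_j$ gives $\hat x_{t_j}=e_j$. The bound on $\|\hat x_v\|_0$ holds because at most $\|x_v\|_1/\theta$ entries of $x_v$ exceed $\theta$.

Fix an edge $(u,v)$. Let $a=\tilde x_u/(1-\theta)$ and $b=\tilde x_v/(1-\theta)$, and let $\lambda=\max\{1,\|a\|_1\}$ and $\mu=\max\{1,\|b\|_1\}$. By symmetry, assume $\lambda\ge\mu$. Put $d=p_u-p_v=a/\lambda-b/\mu$. We claim that $\dn d\le\dn{a-b}$. If $\lambda=1$, then $d=a-b$. Otherwise $\|p_u\|_1=1\ge\|p_v\|_1$, so $\dn d=\|d^+\|_1$. Since $b\ge0$, we have $d\le(a-b)/\lambda$ in every coordinate, so $\|d^+\|_1\le\|(a-b)^+\|_1$, and the claim follows. By (\ref{eq:norm}),
\[ \dn{\hat x_u-\hat x_v}=\tfrac12\|d-d([k])e_1\|_1\le\dn d\le\frac{\dn{\tilde x_u-\tilde x_v}}{1-\theta}. \]
Multiply by $c_{uv}$ and sum over the edges.
\end{proof}

Taking $x=x^*$ gives a solution of cost at most $\LP/(1-\theta)$ with at most $1+1/\theta$ nonzero entries per vertex. We must find such a solution without knowing its support.

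\subsection{Cluster Potentials}

We search for corrections to a crude initial solution. The initial solution comes from splitting the terminals by their binary digits, as is done for isolating cuts~\cite{LP20,AKT21}. Let $\kappa=2\lceil\log_2k\rceil$.

\begin{lemma}[Initial solution]\label{lem:initial}
With high probability, in $\tilde O(m)$ time and $\polylog(n)$ depth, we can compute a feasible $x^0$ whose rows are standard basis vectors and whose cost is at most $\kappa\cdot\LP$.
\end{lemma}
\begin{proof}
For $\ell=1,\ldots,\lceil\log_2k\rceil$, let $J_\ell$ be the set of $j\in[k]$ such that the $\ell$-th bit of $j-1$ is one. For $t$ uniform in $(0,1)$, the set $\{v:x^*_v(J_\ell)>t\}$ contains exactly the terminals indexed by $J_\ell$. Its expected cut capacity is
\[ \sum_{(u,v)\in E}c_{uv}|x^*_u(J_\ell)-x^*_v(J_\ell)|\le\LP. \]
Contract these terminals into one vertex and the other terminals into a second vertex. Theorem~\ref{thm:known} then finds a set $S_\ell$ that contains exactly the terminals indexed by $J_\ell$ and has $\delta(S_\ell)\le2\LP$.

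Membership in the sets $S_\ell$ gives each vertex $v$ a bit string. Set $x^0_v=e_j$ if this string encodes $j-1$ for some $j\in[k]$, and $x^0_v=e_1$ otherwise. Then $x^0$ is feasible. An edge with $x^0_u\ne x^0_v$ costs $c_{uv}$ and crosses some $S_\ell$, which proves the bound.
\end{proof}

Let $U=\cost(x^0)$, so that $0<\LP\le U\le\kappa\cdot\LP$. The next lemma writes $x^*-x^0$ as a sum of short vectors, one for each cluster. The vectors appear only in the analysis.

\begin{lemma}[Clusters]\label{lem:clusters}
With high probability, in $\tilde O(m)$ time and $\polylog(n)$ depth, we can compute a laminar family $\cC$ of nonempty sets of non-terminals, of height $h\le\polylog(n)$, for which there exist vectors $y^*_C\in\R^k$ with
\[ x^*_v=x^0_v+\sum_{C\ni v}y^*_C\quad\forall v\in V,\qquad\|y^*_C\|_1\le4\quad\forall C\in\cC,\qquad\sum_{C\in\cC}\delta(C)\|y^*_C\|_1\le8\beta U. \]
\end{lemma}
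\begin{proof}
Contract all terminals into one vertex $t$, and compute a congestion approximator of the resulting graph $G'$. Replace each member containing $t$ by its complement in $G'$, and discard empty sets and duplicates. Call the result $\cC$. The members containing $t$ formed a chain, so $\cC$ is laminar and the height at most doubles. There are $\polylog(n)$ such members, so this step fits in the time bound. Complementation preserves $\delta(C)$, and it preserves $|b(C)|$ for every demand $b$. Thus $\cC$ is still a congestion approximator of $G'$, and in particular it is nonempty. Each $\delta(C)$ is the same in $G$ and $G'$.

Consider first a vector $z\in\R^V$ that vanishes on the terminals. Let $b$ be any vector on the non-terminals with $|b(C)|\le\delta(C)$ for all $C\in\cC$. Extend it to a demand of $G'$ by choosing $b(t)$, and route this demand by a flow $f$ of congestion $\beta$. Then
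\[ \langle b,z\rangle=\sum_{(u,v)\in E}f(u,v)(z_u-z_v)\le\beta\sum_{(u,v)\in E}c_{uv}|z_u-z_v|, \]
where $f=0$ on edges between terminals. The LP dual of maximizing $\langle b,z\rangle$ over such $b$ is to minimize $\sum_C\delta(C)|y_C|$ subject to $z_v=\sum_{C\ni v}y_C$ for all $v$. By strong duality, the dual has a solution whose value is at most the right-hand side above.

Now let $z=x^*-x^0$ and apply this to each column. We obtain $y_C\in\R^k$ with $z_v=\sum_{C\ni v}y_C$ and
\[ \sum_{C\in\cC}\delta(C)\|y_C\|_1\le\beta\sum_{(u,v)\in E}c_{uv}\|z_u-z_v\|_1\le\beta(2\LP+2U)\le4\beta U. \]

It remains to shorten these vectors. Let $P(a)=a/\lambda_a$, where $\lambda_a=\max\{1,\|a\|_1/2\}$. This map retracts $\R^k$ onto the $\ell_1$-ball of radius $2$. It is $2$-Lipschitz, because for $\lambda_a\ge\lambda_b$,
\[ \|P(a)-P(b)\|_1\le\frac{\|a-b\|_1}{\lambda_a}+\frac{\|b\|_1}{\lambda_b}\cdot\frac{\lambda_a-\lambda_b}{\lambda_a}\le\|a-b\|_1+2(\lambda_a-\lambda_b)\le2\|a-b\|_1. \]
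Define
\[ Z_C=\sum_{C'\in\cC:\,C'\supseteq C}y_{C'},\qquad y^*_C=P(Z_C)-P(Z_C-y_C). \]
Then $\|y^*_C\|_1\le\min\{4,2\|y_C\|_1\}$, which gives both inequalities of the lemma. The clusters containing $v$ form a chain, along which $\sum_{C\ni v}y^*_C$ telescopes to $P(z_v)-P(0)$. This equals $z_v$, since $\|z_v\|_1\le2$.
\end{proof}

\subsection{Solving the Relaxation}

Fix $x^0$ and $\cC$ as above. Laminarity gives $|\cC|\le2n$, and connectivity gives $\delta(C)>0$ for every cluster. The steps in which rounding enters are shown in \textcolor{blue}{blue}.

\paragraph{Main Algorithm.}
Let $\alpha\in(0,1/2]$ be a step size, and set
\[ M=2\beta k|\cC|,\qquad T=\lceil\alpha^{-2}(1+\ln M)\rceil,\qquad q_C=\frac U{k|\cC|\,\delta(C)}. \]
Start from the weights $w^1_{C,j,+}=w^1_{C,j,-}=q_C$ for $C\in\cC$ and $j\in[k]$. Round $i\in[T]$ has five steps. We state them as definitions, and explain later how to carry them out implicitly.
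\begin{enumerate}
\item Normalize each cluster separately, and add up the contributions at each vertex:
\[ W^i_C=1+\sum_{j\in[k]}(w^i_{C,j,+}+w^i_{C,j,-}),\qquad y^i_{C,j}=4\cdot\frac{w^i_{C,j,+}-w^i_{C,j,-}}{W^i_C},\qquad x^i_v=x^0_v+\sum_{C\ni v}y^i_C. \]
No cluster contains a terminal, so $x^i$ is a potential.
\item \textcolor{blue}{Let $\tilde x^i$ be the rounding of $x^i$.}
\item For each edge $(u,v)$, let \textcolor{blue}{$d=\tilde x^i_u-\tilde x^i_v$}. Put $\sigma=+1$ if $\|d^+\|_1\ge\|d^-\|_1$, and $\sigma=-1$ otherwise. Set
\[ f^i_j(u,v)=\begin{cases}\sigma c_{uv}&\text{if }\sigma d_j>0,\\0&\text{otherwise.}\end{cases} \]
Thus the edge picks one direction, and each commodity whose \textcolor{blue}{rounded} potential drops in that direction sends $c_{uv}$ units.\label{step:flow}
\item For each cluster and commodity, define the \emph{relative inflow}
\[ r^i_{C,j}=-\frac{(Bf^i_j)(C)}{\delta(C)}. \]
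\item Set $w^{i+1}_{C,j,\pm}=w^i_{C,j,\pm}(1\pm\alpha r^i_{C,j})$.
\end{enumerate}
At the end, return the cheapest of $\tilde x^1,\ldots,\tilde x^T$.

\paragraph{Oracle guarantee.}
The flow $f^i$ need not be even an approximate best response to $x^i$. The following weaker property is enough.

\begin{lemma}\label{lem:oracle}
In every round, $|r^i_{C,j}|\le1$ for all $C$ and $j$, and
\[ \textcolor{blue}{\cost(\tilde x^i)}-\LP\le\sum_{C\in\cC}\delta(C)\,\langle y^*_C-y^i_C,\ r^i_C\rangle. \]
\end{lemma}
\begin{proof}
The quantity $(Bf^i_j)(C)$ is a signed sum of $f^i_j$ over the edges leaving $C$, and $|f^i_j(u,v)|\le c_{uv}$. This proves the first claim.

Fix an edge $(u,v)$, take $d$ and $\sigma$ from step~\ref{step:flow}, and let $J=\{j:\sigma d_j>0\}$. Then $\sigma d(J)=\dn d$. Rounding is nondecreasing and $1$-Lipschitz, so $\sigma(x^i_{u,j}-x^i_{v,j})\ge\sigma d_j$ for each $j\in J$. Hence
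\[ \langle x^i_u-x^i_v,f^i(u,v)\rangle\ge c_{uv}\,\sigma d(J)=\textcolor{blue}{c_{uv}\dn{\tilde x^i_u-\tilde x^i_v}}. \]
For the optimal solution, (\ref{eq:norm}) gives
\[ \langle x^*_u-x^*_v,f^i(u,v)\rangle=c_{uv}\,\sigma\big(x^*_u(J)-x^*_v(J)\big)\le c_{uv}\dn{x^*_u-x^*_v}. \]
Subtract and sum over the edges. Since $x^i_v-x^*_v=\sum_{C\ni v}(y^i_C-y^*_C)$, we get
\[ \cost(\tilde x^i)-\LP\le\langle x^i-x^*,Bf^i\rangle=\sum_{C\in\cC}\sum_{j\in[k]}(y^i_{C,j}-y^*_{C,j})\,(Bf^i_j)(C). \]
Substituting $(Bf^i_j)(C)=-\delta(C)r^i_{C,j}$ completes the proof.
\end{proof}

\paragraph{Multiplicative Weights Update analysis.}
Each cluster runs the standard MWU method for an $\ell_1$-ball~\cite{KW97,AHK12}, with two experts per commodity and one idle expert of fixed weight $1$. The sum $\sum_C\delta(C)$ can be much larger than $\LP$, so we cannot afford the same regret on every cluster. We need a bound that scales with $\|y^*_C\|_1$ and with the initial weight $q_C$.

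\begin{lemma}[Regret of a cluster]\label{lem:regret}
For every $C\in\cC$,
\[ \sum_{i\in[T]}\langle y^*_C-y^i_C,\ r^i_C\rangle\le\frac{8kq_C}\alpha+\|y^*_C\|_1\Big(\frac{\ln M}\alpha+\alpha T\Big). \]
\end{lemma}
\begin{proof}
We omit the subscript $C$. The update rule gives $W^{i+1}=W^i(1+\frac\alpha4\langle y^i,r^i\rangle)$, and $W^1=1+2kq$. Therefore
\begin{equation}\label{eq:upper}
\ln W^{T+1}\le2kq+\frac\alpha4\sum_{i\in[T]}\langle y^i,r^i\rangle.
\end{equation}

Define $p_{j,\pm}=(y^*_j)^\pm/4$, and let $p_0=1-\|y^*\|_1/4$ for the idle expert. By Lemma~\ref{lem:clusters}, $p$ is a probability distribution, and $p_{j,\pm}\le2\beta U/\delta(C)=qM$. We have $\ln(1+t)\ge t-t^2$ for $|t|\le1/2$. So whenever $p_{j,\pm}>0$,
\[ \ln\frac{w^{T+1}_{j,\pm}}{p_{j,\pm}}=\ln\frac q{p_{j,\pm}}+\sum_{i\in[T]}\ln(1\pm\alpha r^i_j)\ge-\ln M\pm\alpha\sum_{i\in[T]}r^i_j-\alpha^2T. \]
Apply concavity of the logarithm to the experts $a$ with $p_a>0$. The idle expert, if present, contributes $p_0\ln(1/p_0)\ge0$, so
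\begin{equation}\label{eq:lower}
\ln W^{T+1}\ge\sum_{a:\,p_a>0}p_a\ln\frac{w^{T+1}_a}{p_a}\ge\frac\alpha4\sum_{i\in[T]}\langle y^*,r^i\rangle-\frac{\|y^*\|_1}4(\ln M+\alpha^2T).
\end{equation}
Compare (\ref{eq:upper}) with (\ref{eq:lower}) and multiply by $4/\alpha$.
\end{proof}

\begin{lemma}[Approximation]\label{lem:approx}
Some round $i\in[T]$ has $\cost(\tilde x^i)\le\LP+16\alpha\beta U$.
\end{lemma}
\begin{proof}
Sum Lemma~\ref{lem:oracle} over the rounds and apply Lemma~\ref{lem:regret}. We have $\sum_C\delta(C)kq_C=U$ and $\sum_C\delta(C)\|y^*_C\|_1\le8\beta U$, so
\[ \sum_{i\in[T]}\big(\cost(\tilde x^i)-\LP\big)\le\frac{8U}\alpha+8\beta U\Big(\frac{\ln M}\alpha+\alpha T\Big)\le8\beta U\Big(\frac{1+\ln M}\alpha+\alpha T\Big)\le16\alpha\beta UT. \]
The smallest term on the left is at most the average.
\end{proof}

\paragraph{Running time bound.}
There are $2k|\cC|$ weights, so we cannot even initialize them explicitly. The next lemma tells us which of them a round has to read. Call commodity $j$ \emph{heavy} for cluster $C$ in round $i$ if $y^i_{C,j}>\theta/h$.

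\begin{lemma}\label{lem:few}
In every round, each cluster has at most $4h/\theta$ heavy commodities, and $\|\tilde x^i_v\|_0\le5h/\theta$ for each vertex $v$. If $\tilde x^i_{v,j}>0$, then either $x^0_v=e_j$, or $j$ is heavy for a cluster containing $v$.
\end{lemma}
\begin{proof}
The weights are positive, so $\|y^i_C\|_1\le4$ and $\|x^i_v\|_1\le1+4h\le5h$. This gives the two counts. If $x^0_{v,j}=0$ and $j$ is heavy for none of the at most $h$ clusters containing $v$, then $x^i_{v,j}\le\theta$.
\end{proof}

\begin{lemma}\label{lem:time}
After $\tilde O(m)$ preprocessing time, each round can be implemented in $O(mh^3\theta^{-1}\log n)$ time, including the computation of $\tilde x^i$ and its cost. The preprocessing and each round have depth $\polylog(n)$.
\end{lemma}
\begin{proof}
In preprocessing, we list the clusters containing each vertex and compute every $\delta(C)$ and $q_C$.

For each cluster $C$, we keep a fixed binary tree of depth $\lceil\log_2k\rceil$ with leaf set $[k]$. Leaf $j$ stores $w_{C,j,\pm}$. Each node stores two statistics of the leaves $j$ below it: the sum of $w_{C,j,+}+w_{C,j,-}-2q_C$, and the maximum of $w_{C,j,+}-w_{C,j,-}$. Both are zero on a subtree that has never been updated, so a node is allocated only when a leaf below it is first updated.

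The root determines $W_C$, and reading or updating a leaf takes $O(\log k)$ time. To list the heavy commodities, we descend from the root into all nodes whose maximum exceeds $\theta W_C/(4h)$. Each such node has a heavy leaf below it, so this takes $O(\log k)$ time per commodity listed.

By Lemma~\ref{lem:few}, these lists give each vertex $v$ at most $1+4h^2/\theta$ candidates for the support of $\tilde x^i_v$. We evaluate $x^i_{v,j}$ exactly for each candidate, using at most $h$ reads. This produces $\tilde x^i$ in $O(nh^3\theta^{-1}\log n)$ time.

For each edge, step~\ref{step:flow} merges two lists of length at most $5h/\theta$, which also gives the cost of that edge. Hence $f^i$ has $O(mh/\theta)$ nonzero entries. Each of them contributes to $r^i_{C,j}$ for at most $2h$ clusters $C$. We sort these contributions by $(C,j)$ and add them up. Only the leaves with $r^i_{C,j}\ne0$ change, so the sorting and the updates take $O(mh^2\theta^{-1}\log n)$ time.

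In parallel, a round consists of a constant number of sorts, prefix sums, and batches of tree operations. Each batch is processed one tree level at a time, so the depth is $\polylog(n)$.
\end{proof}

\paragraph{Final parameters.}
Set $\theta=\epsilon/8$ and $\alpha=\epsilon/(64\beta\kappa)$, so that $T=\tilde O(\epsilon^{-2})$. Since $U\le\kappa\cdot\LP$, Lemma~\ref{lem:approx} shows that the returned $\tilde x^i$ costs at most $(1+\epsilon/4)\LP$. We make it feasible with Lemma~\ref{lem:repair}. The rows now have $\ell_1$-norm $1$, so rounding and repairing once more leaves at most $1+8/\epsilon$ nonzero entries per vertex. The final cost is at most
\[ \frac{1+\epsilon/4}{(1-\epsilon/8)^2}\,\LP\le\frac{1+\epsilon/4}{1-\epsilon/4}\,\LP\le(1+\epsilon)\LP. \]
By Lemmas~\ref{lem:initial}, \ref{lem:clusters} and~\ref{lem:time}, the time is $\tilde O(Tm/\theta)=\tilde O(\epsilon^{-3}m)$ and the depth is $\tilde O(T)=\tilde O(\epsilon^{-2})$. This proves Theorem~\ref{thm:lp}.

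\section{Multiway Cut in Near-Linear Time}

We now turn the sparse solution into a cut and prove Theorem~\ref{thm:cut}. Following~\cite{KKS04}, a \emph{rounding scheme} for $\Delta_K$ is a random map $g:\Delta_K\to[K]$ with $g(e_a)=a$ for all $a\in[K]$. It has \emph{density} $\rho$ if
\[ \Pr[g(p)\ne g(p')]\le\rho\cdot\tfrac12\|p-p'\|_1\qquad\text{for all }p,p'\in\Delta_K. \]
We say that it \emph{takes time} $\tau\ge K$ if the time to draw $g$, plus the largest time to evaluate $g$ at one point, has expectation at most $\tau$.

\begin{theorem}[\cite{BHPZ26}]\label{thm:bhpz}
For every $K$, there is a rounding scheme for $\Delta_K$ that has density $1.2787$ and takes time $\poly(K)$.
\end{theorem}

This is the scheme behind Theorem~1.1 of~\cite{BHPZ26}. A sample is a list of terminals and thresholds, drawn without looking at the points to be labeled. Running a general scheme with $K=k$ would bring back the dependence on $k$, so we first hash the commodities into a few buckets.

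Some care is needed to translate a bucket back into a terminal. A scheme may assign a point to a bucket in which the point has no mass. Testing whether $x_{v,j}>0$ would then cut arbitrarily short edges with a probability that does not tend to zero. We test instead whether deleting coordinate $j$ changes the scheme's answer. Vertices that pass no such test share one label, like the extra label in the non-opposite cuts of~\cite{AMM17}.

\begin{lemma}[Hashing]\label{lem:hash}
Let $x$ be feasible with $\|x_v\|_0\le s$ for all $v$. Suppose that a rounding scheme for $\Delta_K$, where $K>s$, has density $\rho$ and takes time $\tau$. Then in expected $O(ns\tau)$ time we can sample a multiway cut of expected capacity at most
\[ \rho\Big(1+\frac{4s}{K-1}\Big)\cost(x). \]
\end{lemma}
\begin{proof}
Draw $g$ from the scheme, and independently draw a uniformly random function $\pi:[k]\to[K-1]$. For $p\in\R^k_{\ge0}$ with $\|p\|_1\le1$, define
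\[ H(p)=\sum_{j\in[k]}p_je_{\pi(j)}+(1-\|p\|_1)e_K\in\Delta_K. \]
By (\ref{eq:norm}), we have $\frac12\|H(p)-H(p')\|_1\le\dn{p-p'}$ for every $\pi$. Consequently,
\begin{equation}\label{eq:hash}
\Pr[g(H(p))\ne g(H(p'))]\le\rho\dn{p-p'}.
\end{equation}

Let $x_v^{-j}$ be $x_v$ with coordinate $j$ set to zero, and write
\[ a_v=g(H(x_v)),\qquad a_{v,j}=g(H(x_v^{-j})). \]
Say that $j$ \emph{claims} $v$ if $a_v=\pi(j)$ and $a_{v,j}\ne\pi(j)$. Assign $v$ to the smallest $j$ that claims it, or to $1$ if there is none. If $x_{v,j}=0$, then $a_{v,j}=a_v$, so $j$ does not claim $v$. Hence each vertex needs at most $s+1$ evaluations of $g$, which gives the time bound. For $v=t_j$, we have $a_v=g(e_{\pi(j)})=\pi(j)$ and $a_{v,j}=g(e_K)=K$. Thus $t_j$ is claimed by $j$ alone, and the assignment is a multiway cut.

Fix an edge $(u,v)$, and let $J$ be the union of the supports of $x_u$ and $x_v$, so that $|J|\le2s$. By (\ref{eq:hash}), we have $a_u\ne a_v$ with probability at most $\rho\dn{x_u-x_v}$. If the edge is cut although $a_u=a_v$, then some $j\in J$ claims exactly one endpoint. For this $j$,
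\begin{equation}\label{eq:bad}
a_{u,j}\ne a_{v,j}\qquad\text{and}\qquad\pi(j)\in\{a_{u,j},a_{v,j}\}.
\end{equation}
For a fixed $j$, the pair $(a_{u,j},a_{v,j})$ is determined by $g$ and the values of $\pi$ outside $j$. It is therefore independent of $\pi(j)$. By (\ref{eq:hash}), the probability of (\ref{eq:bad}) is at most
\[ \frac2{K-1}\cdot\rho\dn{x_u^{-j}-x_v^{-j}}\le\frac{2\rho}{K-1}\dn{x_u-x_v}. \]
A union bound over $J$ shows that the edge is cut with probability at most $\rho(1+\frac{4s}{K-1})\dn{x_u-x_v}$. Multiply by $c_{uv}$ and sum over the edges.
\end{proof}

\begin{theorem}[Any scheme in near-linear time]\label{thm:transfer}
Suppose that for every $K$ there is a rounding scheme for $\Delta_K$ that has density $\rho\le2$ and takes time $\tau(K)$. For any $\epsilon\in(0,1)$, we can find with high probability a multiway cut of capacity at most $(\rho+\epsilon)\LP$. For some $K=O(\epsilon^{-2})$, the expected time is $\tilde O(\epsilon^{-3}m+\epsilon^{-2}n\,\tau(K))$ and the expected depth is $\tilde O(\epsilon^{-2}+\epsilon^{-1}\tau(K))$.
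\end{theorem}
\begin{proof}
Let $\eta=\epsilon/14$. Theorem~\ref{thm:lp} with error $\eta$ gives a feasible $x$ of cost at most $(1+\eta)\LP$ with $s=O(1/\eta)$ nonzero entries per vertex. Take $K=1+\lceil4s/\eta\rceil$. Lemma~\ref{lem:hash} samples a cut of expected capacity at most $\rho(1+\eta)^2\LP$. By Markov's inequality, with probability at least $\eta/(1+\eta)$ its capacity is at most
\[ \rho(1+\eta)^3\LP\le\rho(1+7\eta)\LP\le(\rho+\epsilon)\LP. \]
We draw $O(\eta^{-1}\log n)$ independent cuts, compute the capacity of each in $O(m)$ time, and return the cheapest. The time bound follows. Within one sample, all evaluations of $g$ can run in parallel, which gives the depth bound.
\end{proof}

For constant $\epsilon$, both $K$ and $\tau(K)$ are constants. Since $\LP\le\OPT$, applying Theorem~\ref{thm:transfer} to the scheme of Theorem~\ref{thm:bhpz} proves Theorem~\ref{thm:cut}.

\end{document}
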